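\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}

\title[Holomorphic partial hyperbolicity]{Holomorphic partial hyperbolicity on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a partially hyperbolic automorphism of a simply connected compact complex manifold. It fibres over the product of two copies of an explicit K3 surface automorphism whose derivative grows, along every orbit, at a rate strictly below the topological entropy. This surface automorphism is not a Kummer example, yet its Green currents have continuously differentiable potentials.

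\medskip
\noindent\textbf{Keywords:} Partial hyperbolicity, Holomorphic dynamics, K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in partially hyperbolic dynamics is to decide which manifolds can carry it \cite{Wil}. The classical examples all live on manifolds with infinite fundamental group, and simply connected examples were only found much later, by Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR}. Their construction relies on a local modification which has no holomorphic counterpart, and holomorphic systems are expected to be far more rigid \cite{Ghy,XZ}. In this paper, we show that smoothing the nodes of a Kummer surface can slow down its fastest orbits without changing the entropy. We use this to build a holomorphic partially hyperbolic system on a simply connected manifold.

We first fix some terminology. A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-zero, and an integer $k>0$ such that
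\[
\|Df^kv^s\|<\|Df^kv^c\|<\|Df^kv^u\|
\quad\text{and}\quad
\|Df^kv^s\|<1<\|Df^kv^u\|
\]
whenever $v^s$, $v^c$, $v^u$ are unit vectors in the three bundles based at a common point. It is \emph{absolutely} partially hyperbolic if the vectors may be based at different points. An \emph{automorphism} of a complex manifold is a holomorphic diffeomorphism.

To our knowledge, every partially hyperbolic automorphism found so far acts on a manifold with infinite fundamental group. The holomorphic case of the existence problem therefore raises the question of whether this is forced. Our main result shows that it is not.

\begin{theorem}\label{thm:main}
There is a simply connected compact complex manifold $M$ of complex dimension six with an absolutely partially hyperbolic automorphism $f$. The canonical bundle of $M$ is trivial, $f$ preserves a smooth volume, $E^s$ and $E^u$ are holomorphic line bundles, and no foliation is tangent to $E^c$.
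\end{theorem}

Taking the product with the identity map of a projective space gives simply connected examples in every complex dimension greater than six.

The manifold $M$ is a principal torus bundle, and $f$ is hyperbolic along the fibres. This scheme is taken from \cite{GOR}. For the total space to be simply connected, the Chern classes of the bundle must kill the fundamental group of the fibre. The expansion along the fibres is then an eigenvalue of the base map on second cohomology, and this eigenvalue has to dominate the derivative of the base map. For an automorphism $g$ of a K\"ahler surface, the largest such eigenvalue is $e^{\htop(g)}$. Most of our work thus goes into the following result.

\begin{theorem}\label{thm:surface}
There is a projective K3 surface with an automorphism $g$ of positive entropy and without periodic curves such that, for some $C>0$ and $\nu<e^{\htop(g)}$,
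\[
\|D_pg^n\|\le C\nu^{|n|}\qquad\text{for every point $p$ and every $n\in\bbZ$.}
\]
\end{theorem}

To prove Theorem \ref{thm:surface}, we start from a \emph{Kummer example}, that is, an automorphism obtained from an affine map of a complex torus by taking a finite quotient and resolving the singularities. In our Kummer example the inequality only just fails: the derivative grows at precisely the rate $\htop$ at two fixed points on each of sixteen exceptional curves. We smooth the singularities instead of resolving them, in a way which weakens all thirty-two fixed points at once. We then show that no other orbit overtakes them. This is done in Section \ref{sec:surface}, and the bundle is built in Section \ref{sec:bundle}.

\medskip

To place these examples in context, we recall what is known in the smooth and holomorphic settings. Burago and Ivanov proved that the $3$-sphere has no partially hyperbolic diffeomorphism \cite{BI}, whereas \cite{GOR} gives simply connected examples in every real dimension at least six. The base in \cite{GOR} is also a Kummer surface, and the tie between the two rates is broken there by a smooth perturbation of the linear map. A K3 surface has a discrete automorphism group, so in the holomorphic category it is the surface which has to move. Such a deformation affects every orbit, and this is the difficulty that we need to overcome.

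In the holomorphic setting, Ghys showed that Anosov automorphisms of compact complex surfaces are linear maps of tori, and proposed that in all dimensions they should come from infranilmanifolds \cite{Ghy}; see \cite{Zha} for recent work. Xu and Zhang began a systematic study of partially hyperbolic automorphisms \cite{XZ}. They conjecture that in dimension three these come from tori, from skew products over tori, or from holomorphic Anosov flows. In higher dimensions they construct non-algebraic examples, which still fibre over tori. Theorem \ref{thm:main} shows that from dimension six onwards, no classification by models with infinite fundamental group is possible. Our manifold is not K\"ahler, and we do not settle the question for K\"ahler manifolds or in dimensions three to five.

Theorem \ref{thm:surface} also has a consequence for surface dynamics. An automorphism of a K3 surface with positive entropy has two Green currents, which it respectively expands and contracts \cite{Can}. Their local potentials are always H\"older continuous \cite{DS}. Outside the Kummer examples they cannot both be $C^2$, since the product of the two currents is then singular with respect to volume \cite{CD,FT}. We know of no earlier non-Kummer example in which the potentials were shown to be differentiable.

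\begin{corollary}\label{cor:green}
There is a positive entropy automorphism of a projective K3 surface which is not a Kummer example and whose Green currents have $C^{1,\alpha}$ local potentials for some $\alpha>0$.
\end{corollary}

\section{Surface example}\label{sec:surface}

This section is devoted to Theorem \ref{thm:surface} and Corollary \ref{cor:green}. Throughout, $\gamma=(1+\sqrt5)/2$.

For $0<q<1$ and $t\in\bbC$, let
\[
P_t(x,y,z)=x^2+y^2+z^2+qx^2y^2z^2-2(1-q)xyz-(1+t)\,Q(x,y,z),
\]
where $Q=1+q(x^2y^2+y^2z^2+z^2x^2)$. This symmetric polynomial defines a surface $S_t\subset(\bbP^1)^3$ of degree $(2,2,2)$, which is of Markoff type in the sense of \cite{FLST}. As a polynomial in $x$, it is
\[
P_t=a_t(y,z)\,x^2-2(1-q)yz\,x+c_t(y,z),
\]
with
\begin{align*}
a_t(y,z)&=1+qy^2z^2-(1+t)q(y^2+z^2),\\
c_t(y,z)&=y^2+z^2-(1+t)(1+qy^2z^2).
\end{align*}
Let $\Gamma$ be the group generated by the maps
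\[
(x,y,z)\mapsto(-x,-y,z),\qquad
(x,y,z)\mapsto\Big(\frac1{\sqrt q\,x},\frac1{\sqrt q\,y},z\Big),
\]
and by their conjugates under permutations of the coordinates. The first map preserves $P_t$ and the second divides it by $qx^2y^2$, so $\Gamma$ preserves every $S_t$.

We first identify $S_0$. Let $j=\operatorname{cn}/\operatorname{dn}$ be the Jacobi elliptic function of modulus $\sqrt q$, and let $\Sigma$ be the quotient of $\bbC$ by its period lattice. Then $j:\Sigma\to\bbP^1$ is even and of degree two, $j(0)=1$, and the critical points of $j$ are the $2$-torsion points. Translations by the non-zero $2$-torsion points change $j$ into $-j$ and $\pm1/(\sqrt q\,j)$. The classical formulae for $\operatorname{cn}$ and $\operatorname{dn}$ give $(j')^2=(1-j^2)(1-qj^2)$ and
\begin{equation}\label{eq:add}
j(u\pm v)=\frac{(1-q)\,j(u)j(v)\mp j'(u)j'(v)}{a_0(j(u),j(v))}.
\end{equation}
Define $\Phi:\Sigma^2\to(\bbP^1)^3$ by $\Phi(u,v)=(j(u),j(v),j(u+v))$.

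\begin{lem}\label{lem:kummer}
The map $\Phi$ induces an isomorphism from $\Sigma^2/\{\pm1\}$ to $S_0$. The three projections $S_0\to(\bbP^1)^2$ are finite, and $\Gamma$ acts transitively on the sixteen nodes of $S_0$, one of which is $o=(1,1,1)$.
\end{lem}

\begin{proof}
Expanding both sides shows that
\[
(1-q)^2y^2z^2-a_0c_0=(1-y^2)(1-qy^2)(1-z^2)(1-qz^2).
\]
By \eqref{eq:add}, the roots of $P_0(\,\cdot\,,j(u),j(v))$ are therefore $j(u\pm v)$, and the image of $\Phi$ lies in $S_0$.

Suppose that $\Phi(u',v')=\Phi(u,v)$. After an overall change of sign, $(u',v')$ is $(u,v)$ or $(u,-v)$. In the second case $u-v=\pm(u+v)$, so $2u=0$ or $2v=0$, and again $(u',v')=\pm(u,v)$. Thus $\Phi$ is injective modulo $\pm1$. It is an immersion unless two of $u$, $v$, $u+v$ are $2$-torsion points, which happens only at the $2$-torsion points of $\Sigma^2$. There is a local coordinate at $1\in\bbP^1$ in which $j(u)$ becomes $u^2$. Near the origin $\Phi$ is then $(u^2,v^2,(u+v)^2)$, which embeds $\bbC^2/\{\pm1\}$ as a quadratic cone. The map $\Phi$ carries the group of $2$-torsion translations to $\Gamma$, so the same holds at the other torsion points, and $\Gamma$ permutes their images transitively.

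The image of $\Phi$ projects to each $(\bbP^1)^2$ by a finite map of degree two. It is therefore a divisor of degree $(2,2,2)$ contained in the divisor of $P_0$, and so the two coincide.
\end{proof}

From now on $t$ is small. By compactness, the three projections $S_t\to(\bbP^1)^2$ are still finite. Since $Q(o)\neq0$, the surface $S_t$ is given near $o$ by $P_0/Q=t$, and $o$ is a non-degenerate critical point of $P_0/Q$. Using $\Gamma$, we see that $S_t$ is smooth for $t\ne0$. By adjunction and the Lefschetz hyperplane theorem, it is then a K3 surface.

Define an automorphism of $S_t$ by
\[
g_t(x,y,z)=(y,z,x'),
\]
where $x$ and $x'$ are the two roots of $P_t(\,\cdot\,,y,z)$. We will use the following properties:
\begin{itemize}
\item $g_0\circ\Phi=\Phi\circ A$, where $A(u,v)=(v,u+v)$;
\item the involution $(x,y,z)\mapsto(z,y,x)$ conjugates $g_t$ to $g_t^{-1}$; and
\item $g_t^3$ commutes with $\Gamma$.
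\end{itemize}
The first follows from the description of the roots in the preceding proof, and the second is immediate. For the third, note that $\Gamma$ commutes with the exchange of $x$ and $x'$, so $g_t$ acts on $\Gamma$ as a cyclic permutation of the coordinates does.

Near $o$, the map $g_t$ is the restriction of
\begin{equation}\label{eq:ambient}
T_t(x,y,z)=(y,z,R(y,z)-x),\qquad R(y,z)=\frac{2(1-q)yz}{a_t(y,z)}.
\end{equation}
This map satisfies $P_t\circ T_t=P_t$ and $\det DT_t=-1$. At $q=0$ it is the Fibonacci trace map, which is well known to have a curve of period two points through $o$; see \cite{DG}. We follow these points to $q>0$.

\begin{lem}\label{lem:period}
Let $q>0$ be sufficiently small. For all small real $t<0$, the map $g_t$ has an orbit of period exactly two which tends to $o$ as $t\to0$. The eigenvalues of $Dg_t^2$ on this orbit are $\mu$ and $\mu^{-1}$, where $1<\mu<\gamma^4$.
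\end{lem}

\begin{proof}
If $x$ and $y$ are the two roots of $P_t(\,\cdot\,,x,y)$, then $(x,y,x)$ and $(y,x,y)$ lie on $S_t$ and are exchanged by $g_t$. In terms of $e_1=x+y$ and $e_2=xy$, this condition reads
\[
a_t(x,y)\,e_1=2(1-q)e_2,\qquad a_t(x,y)\,e_2=c_t(x,y).
\]
These are real polynomial equations in $(e_1,e_2,q,t)$, and $(e_1,e_2)=(2,1)$ solves them whenever $t=0$. At $q=0$ they become
\[
e_1-2e_2=0,\qquad e_1^2-3e_2=1+t,
\]
whose Jacobian determinant at $(2,1)$ is $5$. The implicit function theorem gives a real analytic solution for $(q,t)$ near $(0,0)$, equal to $(2,1)$ when $t=0$. At $(q,t)=(0,0)$ we find that $\partial_te_2=1/5$, and that the $t$-derivative of $(x-y)^2=e_1^2-4e_2$ is $4/5$. Hence $x\neq y$ for small $q$ and small $t\ne0$. The numbers $x$ and $y$ themselves need not be real.

Put $r_1=\partial_1R(y,x)$ and $r_2=\partial_2R(y,x)$. As $R$ is symmetric, the derivative of $T_t^2$ at $(x,y,x)$ is
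\[
\begin{pmatrix}0&1&0\\0&0&1\\-1&r_2&r_1\end{pmatrix}
\begin{pmatrix}0&1&0\\0&0&1\\-1&r_1&r_2\end{pmatrix},
\]
which has determinant $1$ and trace $r_1+r_2+r_1r_2$. For $t\neq0$ it fixes the non-zero covector $dP_t$. Its restriction to the tangent plane of $S_t$ thus has determinant $1$ and trace
\[
\tau=r_1+r_2+r_1r_2-1.
\]
This expression is symmetric in $x$ and $y$, so $\tau$ is a real-valued analytic function of $(q,t)$ near $(0,0)$. When $t=0$ we have $r_1=r_2=2$, and so $\tau(q,0)=7=\gamma^4+\gamma^{-4}$. When $q=0$ we have $r_1=2x$ and $r_2=2y$, and so $\tau=8e_2-1$ and $\partial_t\tau(0,0)=8/5$. It follows that $\partial_t\tau(q,0)>0$ for small $q$. Then $2<\tau<7$ for small $t<0$, which is the claim.
\end{proof}

We fix such a $q$ for the rest of the paper. To compare $g_t$ with the linear model, we put the surfaces into a smooth family.

\begin{lem}\label{lem:family}
There is a proper holomorphic submersion $\mathcal X\to\Delta$ over a disc, with fibres $X_\eps$, and an automorphism of $\mathcal X$ restricting to maps $G_\eps:X_\eps\to X_\eps$, such that:
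\begin{itemize}
\item for $\eps\neq0$, we have $(X_\eps,G_\eps)=(S_t,g_t^6)$ with $t=-\eps^2$;
\item $X_0$ is the minimal resolution of $\Sigma^2/\{\pm1\}$, and $G_0$ is induced by $A^6$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the threefold $\{P_0+\eps^2Q=0\}\subset(\bbP^1)^3\times\Delta$. Its singularities are sixteen ordinary double points, located at the nodes of $S_0$. Blowing up such a point produces a smooth quadric surface, and either of its two rulings can be contracted. Atiyah \cite{Ati} showed that doing this at each double point yields a smooth family whose central fibre is the minimal resolution of $S_0$. Let $\mathcal X$ be this family.

The maps $g_t^6$ define an automorphism of the singular threefold, and it fixes each double point because $A^3\equiv I \pmod 2$. It lifts to the blow-up, and it descends to $\mathcal X$ provided that it does not exchange the two rulings of any of the quadrics. Near $(o,0)$ it extends to the map $(p,\eps)\mapsto(T_{-\eps^2}^6(p),\eps)$, which preserves the defining function and has determinant $1$. Its derivative at $(o,0)$ thus lies in the special orthogonal group of the quadratic part of that function. This group is connected, so the rulings are not exchanged. The other double points are obtained by applying $\Gamma$.
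\end{proof}

The matrix of $A$ is real and symmetric, with eigenvalues $\gamma$ and $-\gamma^{-1}$. In unitary coordinates $(z_1,z_2)$ centred at any $2$-torsion point, the map $B=A^6$ is therefore
\[
B(z_1,z_2)=(\lambda z_1,\lambda^{-1}z_2),\qquad\lambda=\gamma^6.
\]
Near the corresponding exceptional curve, $X_0$ is covered by the chart $(s,m)=(z_1^2,z_2/z_1)$ and by the chart with $z_1$ and $z_2$ exchanged. In the first chart the curve is $\{s=0\}$ and
\begin{equation}\label{eq:chart}
G_0(s,m)=(\lambda^2s,\lambda^{-2}m).
\end{equation}
Each exceptional curve thus contains exactly two fixed points, $m=0$ and $m=\infty$, both with eigenvalues $\lambda^{\pm2}$. Let $\Lambda$ be the set of these thirty-two points. Next we find a metric for which they are the only points of maximal expansion.

\begin{lem}\label{lem:metric}
There is a smooth Hermitian metric on $X_0$ such that the eigenlines of $DG_0$ are orthogonal at each point of $\Lambda$, and $\|D_pG_0\|<\lambda^2$ for all $p\notin\Lambda$.
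\end{lem}

\begin{proof}
Let $\rho$ be the flat distance on $\Sigma^2$ to the set of $2$-torsion points. Since $B$ preserves this set, $\lambda^{-1}\rho\le\rho\circ B\le\lambda\rho$. Choose $r>0$ so that the balls of radius $2r$ about the torsion points are embedded and disjoint. Let $h:[0,\infty)\to[0,\infty)$ be smooth, concave and non-decreasing, equal to $\xi-\xi^3$ for $\xi$ near $0$, and constant for $\xi\geq r^2$. Then $h(\xi)/\xi$ is strictly decreasing, so $h(\lambda^2\xi)<\lambda^2h(\xi)$ for $\xi>0$. Let $\beta\geq0$ be a smooth function of $\rho$ which equals $1$ near $\rho=0$ and vanishes for $\rho\ge r$. Away from the torsion points, define Hermitian forms
\[
\omega_1=h(\rho^2)\,(|dz_1|^2+|dz_2|^2),\qquad
\omega_2=\beta\,\rho^{-4}\,|z_1\,dz_2-z_2\,dz_1|^2 .
\]

By the choice of $h$, the form $\lambda^4\omega_1-B^*\omega_1$ is positive definite wherever $\rho>0$. Since $B$ preserves $z_1\,dz_2-z_2\,dz_1$, we also have $B^*\omega_2\le\lambda^4\omega_2$ on a punctured open neighbourhood of the torsion points. Outside this neighbourhood, $B^*\omega_2$ is bounded and $\lambda^4\omega_1-B^*\omega_1$ is uniformly positive. For small $\kappa>0$, the metric $\omega=\omega_1+\kappa\omega_2$ thus satisfies $B^*\omega<\lambda^4\omega$ wherever $\rho>0$. It is invariant under $\pm1$, so it gives the required inequality off the exceptional curves.

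In the chart $(s,m)$ we have $\rho^4=|s|^2(1+|m|^2)^2$, and near $s=0$,
\begin{align*}
\omega_1&=(1-\rho^4)(1+|m|^2)\Big(\tfrac14|ds|^2+\big|\tfrac12m\,ds+s\,dm\big|^2\Big),\\
\omega_2&=(1+|m|^2)^{-2}\,|dm|^2 .
\end{align*}
These forms are smooth, and on $s=0$ they give
\[
\omega=\tfrac14(1+|m|^2)^2|ds|^2+\kappa(1+|m|^2)^{-2}|dm|^2.
\]
The other chart is symmetric, so $\omega$ extends to a metric on $X_0$, and the eigenlines at $\Lambda$ are orthogonal. By \eqref{eq:chart}, the singular values of $DG_0$ at $(0,m)$ are $J$ and $J^{-1}$, where
\[
J=\frac{\lambda^2+\lambda^{-2}|m|^2}{1+|m|^2}.
\]
For $m\neq0,\infty$ we have $\lambda^{-2}<J<\lambda^2$, as needed.
\end{proof}

We now show that the continuations of the points of $\Lambda$ remain the fastest orbits. The argument is of a kind used in ergodic optimisation to show that a maximising periodic orbit persists; compare \cite{YH}.

\begin{prop}\label{prop:bound}
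For each small real $t<0$ there is $C>0$ such that $\|D_pg_t^n\|\le C\mu^{|n|/2}$ for all $p\in S_t$ and $n\in\bbZ$, where $\mu$ is given by Lemma \ref{lem:period}.
\end{prop}

\begin{proof}
Write $t=-\eps^2$ with $\eps$ real. Each $p\in\Lambda$ is hyperbolic, so it has a locally unique continuation $p_\eps$ as a fixed point of $G_\eps$. As $\eps\to0$, the two points given by Lemma \ref{lem:period} can accumulate in $\mathcal X$ only at fixed points of $G_0$ on the exceptional curve over $o$. Being distinct, they are the continuations of the two points of $\Lambda$ on that curve. Since $\Gamma$ commutes with $g_t^6$, their images under $\Gamma$ account in the same way for the rest of $\Lambda$. Hence $DG_\eps$ has eigenvalues $\mu^{\pm3}$ at every $p_\eps$.

Trivialise the family smoothly in such a way that each $p_\eps$ becomes the constant point $p$. Extend the metric of Lemma \ref{lem:metric} to a smooth family of Hermitian metrics on the fibres $X_\eps$. After a change of size $O(\eps)$ near $\Lambda$, we may assume that the eigenlines of $D_pG_\eps$ are orthogonal for each $p\in\Lambda$. Define
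\[
\psi_\eps(w)=\log\|D_wG_\eps\|-3\log\mu,
\]
where $\mu=\gamma^4$ when $\eps=0$. This function is jointly continuous, it vanishes on $\Lambda$ for every $\eps$, and $\psi_0<0$ off $\Lambda$. It is jointly smooth for $w$ near $\Lambda$ and $\eps$ small, because there the complex linear map $D_wG_\eps$ has two distinct singular values.

Around each $p\in\Lambda$, choose coordinates $w=(w_1,w_2)$ in which $G_0(w)=(\lambda^2w_1,\lambda^{-2}w_2)$, and write $|w|=|w_1|+|w_2|$. Choose disjoint open balls $U_p$ about these points, small enough that for small $\eps$ the set $G_\eps(U_p)$ lies in a fixed compact part of the same chart and misses the other balls. Let $U$ be their union. The smooth function $\psi_\eps(w)-\psi_0(w)$ vanishes both when $\eps=0$ and when $w=0$. Since $\psi_0\le0$, there is $C_1$ such that
\begin{equation}\label{eq:inside}
\psi_\eps(w)\le C_1|\eps|\,|w|\qquad\text{on }U.
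\end{equation}
By compactness, there is $\delta>0$ such that for all small $\eps$,
\begin{equation}\label{eq:outside}
\psi_\eps\le-\delta\qquad\text{off }U.
\end{equation}

On $U_p$ we have $G_\eps(w)=G_0(w)+O(|\eps||w|)$. For small $\eps$, the function $V(w)=|w_1|-|w_2|$ therefore satisfies
\[
V(G_\eps(w))-V(w)\ge\tfrac12|w| .
\]
Summing this inequality shows that the sum of $|w|$ along any orbit segment in $U$ is bounded, independently of $\eps$ and of the length of the segment. By \eqref{eq:inside}, once $\eps$ is small enough, the sum of $\psi_\eps$ along any such segment is at most $\delta$.

Now take an arbitrary orbit segment of length $n$, and suppose that $k$ of its points lie outside $U$. The remaining points form at most $k+1$ segments in $U$. By \eqref{eq:outside}, the sum of $\psi_\eps$ along the whole segment is at most $(k+1)\delta-k\delta=\delta$. Thus $\|DG_\eps^n\|\le e^\delta\mu^{3n}$ everywhere. As $G_\eps=g_t^6$, this proves the claim for $n\geq0$. The case $n<0$ follows because $g_t$ is holomorphically conjugate to its inverse.
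\end{proof}

We fix such a $t<0$, and write $S=S_t$, $g=g_t$ and $\nu=\sqrt\mu<\gamma^2$.

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $H_1,H_2,H_3\in H^2(S,\bbZ)$ be the pullbacks of the class of a point under the three coordinates. Clearly $g^*H_1=H_2$ and $g^*H_2=H_3$. The projection to the $(y,z)$-coordinates sends a curve $\{x=\text{const}\}$ to a curve of degree $(2,2)$, whose full preimage is $\{x=\text{const}\}\cup\{x'=\text{const}\}$. Hence $g^*H_3=2H_2+2H_3-H_1$. The class $H=H_1+H_2$ is ample, since the projection to the $(x,y)$-coordinates is finite, and it satisfies
\begin{equation}\label{eq:rec}
(g^2)^*H-3g^*H+H=0.
\end{equation}
The roots of this recurrence are $\gamma^{\pm2}$, so the positive integers $(g^n)^*H\cdot H$ grow like $\gamma^{2n}$. By the theorems of Gromov and Yomdin \cite{Gro,Yom}, the entropy of an automorphism of a projective surface is the exponential growth rate of these numbers. Thus $e^{\htop(g)}=\gamma^2>\nu$, and Proposition \ref{prop:bound} gives the stated bound.

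If $Z$ were a periodic curve, then the sum $Z'$ of the curves in its orbit would be invariant. Intersecting \eqref{eq:rec} with $Z'$ would give $H\cdot Z'=0$, which contradicts ampleness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:green}]
A K3 surface is not a finite quotient of a torus. Indeed, both have trivial canonical bundle, so the quotient map would be an unramified covering of a simply connected surface. A Kummer example on a K3 surface therefore has exceptional curves, and these are periodic. Hence $g$ is not a Kummer example.

Let $\theta$ be a smooth closed real $(1,1)$-form representing the component of $H$ in the $\gamma^2$-eigenspace of $g^*$. Write $\gamma^{-2}g^*\theta=\theta+dd^cu$ with $u$ smooth. Up to scale, the expanded Green current is
\[
\lim_{n\to\infty}\gamma^{-2n}(g^n)^*\theta=\theta+dd^c\sum_{n\ge0}\gamma^{-2n}\,u\circ g^n .
\]
We have $\|u\circ g^n\|_{C^1}=O(\nu^n)$, and the chain rule gives $\|u\circ g^n\|_{C^2}=O(L^n)$ for some $L$. By interpolation, the series converges in $C^{1,\alpha}$ whenever $\nu^{1-\alpha}L^\alpha<\gamma^2$, and this holds for small $\alpha>0$. The contracted current is treated using $g^{-1}$.
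\end{proof}

\section{Bundle construction}\label{sec:bundle}

We now use the automorphism $g$ to prove Theorem \ref{thm:main}. The first step is to lift $g$ to a bundle with non-compact fibres. We identify $(\bbC^*)^2$ with $\bbC^2/\bbZ^2$, and let the matrix
\[
N=\begin{pmatrix}0&1\\-1&3\end{pmatrix},
\]
whose eigenvalues are $\gamma^{\pm2}$, act on this group.

\begin{lem}\label{lem:lift}
There is a holomorphic principal $(\bbC^*)^2$-bundle $Y\to S$ with $Y$ simply connected, and an automorphism $\tilde g$ of $Y$ covering $g$, such that $\tilde g(k\cdot p)=N(k)\cdot\tilde g(p)$ for all $k\in(\bbC^*)^2$ and $p\in Y$.
\end{lem}

\begin{proof}
Let $\hat P(v_1,v_2,v_3)$, with $v_i\in\bbC^2$, be the homogenisation of $P_t$, and let $\hat S$ be its zero set in $(\bbC^2\setminus\{0\})^3$. This is a principal $(\bbC^*)^3$-bundle over $S$. By the Lefschetz hyperplane theorem, $S$ is simply connected and $\pi_2(S)\to\pi_2((\bbP^1)^3)$ is onto. The boundary map $\pi_2((\bbP^1)^3)\to\pi_1((\bbC^*)^3)$ of the ambient bundle is an isomorphism. The homotopy exact sequence then shows that $\hat S$ is simply connected.

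For $(v_1,v_2,v_3)\in\hat S$, the quadratic form $\hat P(\,\cdot\,,v_2,v_3)$ vanishes at $v_1$. It is not identically zero, as the projections of $S$ are finite. So there is a unique $v_1'\neq0$, depending holomorphically on the point, with
\[
\hat P(w,v_2,v_3)=\det(w,v_1)\det(w,v_1')\qquad\text{for all }w\in\bbC^2.
\]
The map $(v_1,v_2,v_3)\mapsto(v_2,v_3,v_1')$ covers $g$. It is equivariant with respect to the automorphism
\[
(l_1,l_2,l_3)\mapsto(l_2,\;l_3,\;l_1^{-1}l_2^2l_3^2)
\]
of the structure group, and so it is an automorphism of $\hat S$.

The homomorphism $(l_1,l_2,l_3)\mapsto(k_1,k_2)=(l_1l_2,l_2l_3)$ is onto, and its kernel $K=\{(l,l^{-1},l)\}$ is connected. It carries the automorphism above to $(k_1,k_2)\mapsto(k_2,k_1^{-1}k_2^3)$, which is $N$. Thus $Y=\hat S/K$ has the required properties.
\end{proof}

To make the fibres compact without creating loops, we combine two copies of $Y$. This is the device by which Calabi and Eckmann put complex structures on products of odd-dimensional spheres \cite{CE}. Let $\bbT=\bbC^2/\bbZ[i]^2$, a complex torus on which $N$ acts holomorphically.

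\begin{prop}\label{prop:bundle}
There is a holomorphic principal $\bbT$-bundle $\pi:M\to S\times S$ with $M$ simply connected, and an automorphism $f$ of $M$ covering $g\times g$, such that $f(k\cdot p)=N(k)\cdot f(p)$ for all $k\in\bbT$ and $p\in M$.
\end{prop}

\begin{proof}
The product $Y\times Y$ is a principal bundle over $S\times S$ with structure group $(\bbC^2/\bbZ^2)^2$. The holomorphic homomorphism
\[
(\bbC^2/\bbZ^2)^2\to\bbT,\qquad(\zeta,\zeta')\mapsto\zeta+i\zeta',
\]
is onto and carries $N\times N$ to $N$. Its kernel $K'$ is the image of the subspace $\{\zeta+i\zeta'=0\}$, and so is connected. Let $M=(Y\times Y)/K'$ be the associated $\bbT$-bundle, and let $f$ be induced by $\tilde g\times\tilde g$. As $Y\times Y\to M$ is a fibre bundle with connected fibres and simply connected total space, $M$ is simply connected.
\end{proof}

It remains to check partial hyperbolicity. This is an instance of the criterion in \cite[Section 7]{GOR}, and we include a direct argument.

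\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M$ and $f$ be as in Proposition \ref{prop:bundle}, so that $M$ is compact and of complex dimension six. The action of $\bbT$ identifies the vertical bundle $\ker D\pi$ with $M\times\bbC^2$, on which $Df$ acts by $N$. The eigenlines of $N$ give invariant holomorphic line bundles $E^s$ and $E^u$, on which $Df$ is multiplication by $\gamma^{-2}$ and $\gamma^2$ respectively.

Choose a smooth complex linear form $\sigma:TM\to\bbC$ whose restriction to the vertical bundle is the coordinate along $E^u$ in a fixed eigenbasis of $N$. The form $\eta=\gamma^{-2}f^*\sigma-\sigma$ vanishes on the vertical bundle, so $|\eta(v)|\le C_2\|D\pi(v)\|$ for some $C_2$. By Proposition \ref{prop:bound}, $\|(f^n)^*\eta\|=O(\nu^n)$. Since $\nu<\gamma^2$, the limit
\[
\sigma^u=\lim_{n\to\infty}\gamma^{-2n}(f^n)^*\sigma=\sigma+\sum_{n\geq0}\gamma^{-2n}(f^n)^*\eta
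\]
is uniform. The continuous form $\sigma^u$ agrees with $\sigma$ on the vertical bundle and satisfies $f^*\sigma^u=\gamma^2\sigma^u$. Using $f^{-1}$ and $E^s$, we obtain a form $\sigma^s$ in the same way.

Then $E^c=\ker\sigma^s\cap\ker\sigma^u$ is a continuous invariant complement to $E^s\oplus E^u$. The map $D\pi$ sends each fibre of $E^c$ isomorphically to a tangent space of $S\times S$. By compactness and Proposition \ref{prop:bound}, there is $C_3$ such that
\[
C_3^{-1}\nu^{-n}\le\|Df^nv^c\|\le C_3\,\nu^n
\]
for all unit vectors $v^c\in E^c$ and all $n\ge0$. As $\nu<\gamma^2$, the map $f$ is absolutely partially hyperbolic.

The vertical bundle and the canonical bundle of $S\times S$ are both holomorphically trivial, so $M$ has a nowhere vanishing holomorphic $6$-form $\Omega$. The form $f^*\Omega$ is a constant multiple of $\Omega$. Integrating $\Omega\wedge\overline\Omega$ shows that the constant has modulus one, and so $f$ preserves this volume form.

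Finally, suppose that some foliation is tangent to $E^c$. Each leaf is complete, and $\pi$ restricts on it to a local diffeomorphism whose derivative has uniformly bounded inverse. The leaf therefore covers $S\times S$. Since $S\times S$ is simply connected, the leaf is a section, and so $M$ is homeomorphic to $S\times S\times\bbT$. This is impossible, as $M$ is simply connected.
\end{proof}

We close by explaining why $M$ is not K\"ahler. A K\"ahler form could be averaged so as to be $\bbT$-invariant. As $M$ is simply connected, the action of any circle subgroup of $\bbT$ would then be Hamiltonian, and it would fix a point where its Hamiltonian is maximal. But $\bbT$ acts freely. The same reasoning applies to any holomorphic principal torus bundle, so a simply connected K\"ahler example, if there is one, will need a different source of hyperbolicity.

\end{document}
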